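\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}\newcommand{\EE}{\mathbb E}
\newcommand{\calO}{\mathcal O}\newcommand{\calA}{\mathcal A}
\newcommand{\calI}{\mathcal I}\newcommand{\calJ}{\mathcal J}
\newcommand{\calL}{\mathcal L}\newcommand{\calM}{\mathcal M}
\newcommand{\calN}{\mathcal N}\newcommand{\calG}{\mathcal G}
\newcommand{\frakp}{\mathfrak p}\newcommand{\frakS}{\mathfrak S}
\newcommand{\frakA}{\mathfrak A}\newcommand{\sfM}{\mathsf M}
\DeclareMathOperator{\Cl}{Cl}\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Aut}{Aut}
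\DeclareMathOperator{\Sur}{Sur}\DeclareMathOperator{\Inj}{Inj}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\rDisc}{rDisc}\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Mat}{Mat}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ev}{ev}\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\tp}{top}

\title{On the Distribution of Class Groups of Abelian Extensions:\\ from Good Primes to Bad Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a finite abelian group and $p$ an odd prime dividing $|\Gamma|$. For each nontrivial primitive idempotent $e$ of $\Q_p[\Gamma]$, Liu conjectured a Cohen--Lenstra distribution for a module $I_e\cdot e\Cl(K)$ obtained by removing genus theory from the class group of a random $\Gamma$-extension $K$. We study the idempotents whose character has order divisible by $p$ and by another prime. For these we prove the conjectured distribution over $\F_q(t)$ for every fixed $q\geq q_0(\Gamma)$, and each conjectured moment for every fixed large $q$. Over $\Q$ we prove the conjectured distribution when $p=3$ and the character has order $2\cdot3^n$, and in particular for cyclic sextic fields. In general we deduce it from a weak upper bound for class groups at good primes, and we show that a bound of this order is necessary for some $\Gamma$. Without any hypothesis, we show that the class group modulo ramified primes follows the Cohen--Lenstra law up to escape of mass.
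\end{abstract}

\maketitle

\section{Introduction}

The heuristics of Cohen and Lenstra \cite{CL}, extended by Cohen and Martinet \cite{CM}, predict the distribution of the $p$-part of the class group of a random $\Gamma$-extension when $p$ is good, that is, when $p\nmid|\Gamma|$. At a bad prime, genus theory makes the class group large. For $\Gamma=\Z/p\Z$, Gerth \cite{Gerth} proposed that the Cohen--Lenstra law reappears after the genus part is removed, and Smith \cite{Smith} proved this. Liu \cite{Liu} extended the conjecture to every finite abelian group.

When $\Gamma$ is not a $p$-group, Liu's conjecture involves both kinds of primes. The module in question depends on the class group of a varying subfield for which $p$ is good, and the distribution of that class group is unknown, even over a fixed field $\F_q(t)$. In this paper, we show that a weak upper bound for this class group is enough to determine the distribution at the bad prime exactly.

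\subsection{Main results}

Throughout, $\Gamma$ is a finite abelian group and $p$ is an odd prime dividing $|\Gamma|$. The base field $Q$ is either $\Q$, or $\F_q(t)$ with $\gcd(q,|\Gamma|)=1$ and $p\nmid q-1$. Let $\calA(X)$ be the set of $\Gamma$-extensions $K/Q$ that split completely at $\infty$ and satisfy $\rDisc K\leq X$, where $\rDisc K$ is the product of the norms of the ramified primes. We write $\PP_X$ and $\EE_X$ for probability and expectation under the uniform measure on $\calA(X)$.

Let $e$ be a primitive idempotent of $\Q_p[\Gamma]$. Then $\calO:=e\Z_p[\Gamma]$ is a discrete valuation ring, and we denote its residue field by $k$. The character $\chi:\Gamma\to\calO^\times$, $\gamma\mapsto e\gamma$, has order $p^nm$ with $p\nmid m$. We call $e$ \emph{mixed} if $n\geq1$ and $m>1$. Following \cite{Liu}, put
\[
e\Cl(K):=\calO\otimes_{\Z[\Gamma]}\Cl(K),\qquad
I_e:=\bigcap_{1\neq\gamma\in\Gamma}\Big(1-\chi(\gamma),\ \sum_{j=1}^{|\gamma|}\chi(\gamma)^j\Big)\subset\calO .
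\]
Liu's conjecture \cite[Conjecture 12.2]{Liu} states that, for $\chi\ne1$ and every finite $\calO$-module $M$,
\begin{align}
\lim_{X\to\infty}\PP_X\big(I_e\cdot e\Cl(K)\simeq M\big)&=\mu(M):=\frac{1}{|M|\,|\Aut_\calO M|}\prod_{i\geq2}(1-|k|^{-i}),\label{eq:prob}\\
\lim_{X\to\infty}\EE_X\,\#\Sur_\calO\big(I_e\cdot e\Cl(K),M\big)&=\frac1{|M|}.\label{eq:mom}
\end{align}

\begin{theorem}\label{thm:A}
Let $e$ be mixed.
\begin{enumerate}
\item If $Q=\F_q(t)$ and $q\geq q_0(\Gamma)$, then \eqref{eq:prob} holds for every $M$.
\item If $Q=\F_q(t)$ and $q\geq q_0(\Gamma,M)$, then \eqref{eq:mom} holds.
\item If $Q=\Q$, $p=3$ and $m=2$, then \eqref{eq:prob} holds for every $M$.
\end{enumerate}
\end{theorem}

There is no limit in $q$ here, and the threshold in (1) does not depend on $M$. As an example of (3), the faithful part $e\Cl(K)$ of the $3$-class group of a real cyclic sextic field is killed by $1-\zeta_3$ with probability $\prod_{i\ge2}(1-3^{-i})=0.840\ldots$.

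Theorem \ref{thm:A} comes from a general reduction to good primes. Let $\chi'$ be the part of $\chi$ of order $m$, let $F\subset K$ be the cyclic extension of degree $m$ cut out by $\chi'$, and put
\[
d_0:=\dim_k k\otimes_{\Z[\Gamma]}\Cl(F),\qquad \delta:=\frac1{32|\Gamma|^2}.
\]
Consider the hypothesis
\begin{equation}\label{eq:H}
\lim_{X\to\infty}\PP_X(d_0>\delta\log\log X)=0.\tag{H}
\end{equation}

\begin{theorem}\label{thm:B}
Assume $m>1$ and \eqref{eq:H}.
\begin{enumerate}
\item If $n\geq1$, then \eqref{eq:prob} holds for every $M$.
\item If $n=0$, then $I_e\cdot e\Cl(K)\simeq e\Cl(F)$ with probability tending to $1$.
\end{enumerate}
\end{theorem}

Hypothesis \eqref{eq:H} follows from the upper bounds in the Cohen--Lenstra--Martinet moment conjecture for $F$, even if these are weakened by a fixed power of $\log X$ (Lemma \ref{lem:transfer}). Conversely, if $e$ is mixed and $\chi$ is not injective on the Sylow $p$-subgroup of $\Gamma$, then \eqref{eq:prob} implies \eqref{eq:H} with a larger constant in place of $\delta$ (Proposition \ref{prop:necessary}).

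The next theorem needs no hypothesis. Let $K_\chi\subset K$ be the field cut out by $\chi$, and let $\Cl^\flat(K_\chi)$ be its class group modulo the classes of the primes ramified over $Q$.

\begin{theorem}\label{thm:C}
Let $e$ be mixed. There is a function $c(X)\in[0,1]$ such that, for every $M$,
\[
\PP_X\big(e\Cl^\flat(K_\chi)\simeq M\big)=c(X)\mu(M)+o(1).
\]
Under \eqref{eq:H} one can take $c(X)=1$.
\end{theorem}

Finally, consider the map $\rho_K:\Cl(K)[p^\infty]\to\bigoplus_e e\Cl(K)$. Its kernel is studied in \cite[Theorem 1.4]{Liu}, which leaves open the case $\Gamma=\Z/p\Z\times\Gamma'$ with $\Gamma'\ne1$ and $p\nmid|\Gamma'|$.

\begin{theorem}\label{thm:D}
Suppose $p^2\nmid|\Gamma|$ and \eqref{eq:H} holds for every $e$ with $m>1$. Then $\ker\rho_K=0$ with probability tending to $1$. This applies when $Q=\F_q(t)$ with $q\geq q_0(\Gamma)$, and when $Q=\Q$, $p=3$ and $\Gamma=\Z/3\Z\times(\Z/2\Z)^j$.
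\end{theorem}

We do not prove the whole of Liu's conjecture. The cases $m=1$ and $p=2$ are not treated. For $n=0$, Theorem \ref{thm:B} only turns \eqref{eq:prob} into a problem at a good prime. Over $\Q$, we verify \eqref{eq:H} only for $(p,m)=(3,2)$.

\subsection{Comparison to previous work}

\subsubsection{Comparing to results at bad primes}
The case $\Gamma=\Z/p\Z$ over $\Q$ is due to Smith \cite{Smith}; for odd $p$ it was first proved under GRH by Koymans and Pagano \cite{KP}. See \cite{KPS} for related work over function fields. Smith's theorems concern twists of a fixed Galois module. Here the residual character $\chi'$ varies, and its conductor is typically a power of $X$. Koymans and Liu \cite{KL} determine the genus-theoretic part of the class group for almost all abelian $p$-extensions, whereas we study the complementary part.

\subsubsection{Comparing to results from Hurwitz spaces}
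Liu \cite[Theorem 1.2(2)]{Liu} proved a weighted form of \eqref{eq:mom} in which $q\to\infty$ before $X\to\infty$. For mixed $e$, Theorem \ref{thm:A}(2) removes both the weight and the limit in $q$. At good primes, the work of Ellenberg, Venkatesh and Westerland \cite{EVW} and of Landesman and Levy \cite{LL} controls finitely many moments for each fixed $q$, which does not determine a distribution. We use \cite{LL} only as an upper bound.

\subsection{Methods and outline of the paper}

In Section \ref{sec:selmer} we compare $I_e\cdot e\Cl(K)$ with a Selmer group. In Section \ref{sec:boxes} we cut $\calA(X)$ into boxes, on which $F$ is constant and many ramified primes move independently. The moving primes that split in $F$ determine the rank of the Selmer group through a large random matrix (Section \ref{sec:rank}). This matrix absorbs $\Cl(F)$ once its size exceeds $d_0$. The other moving primes do not change the rank. As they move, the Selmer groups are specializations of one matrix over a group ring. In Section \ref{sec:matrices} we show that these specializations equidistribute after a random change of bases. The theorems are proved in Sections \ref{sec:proofs} and \ref{sec:proofA}.

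The use of grids of twists, and of alternating sums over cubes to produce Frobenius symbols, is due to Smith \cite{Smith}. The distinction between primes that do and do not affect a Selmer group, and the word ``silent'', come from Mazur and Rubin \cite{MR2}. The count in Section \ref{sec:rank} is in the tradition of \cite{Gerth}. We also use Nekov\'a\v r's Selmer complexes \cite{Nek}. Group rings of tame twists appear in the horizontal Iwasawa theory of Kriz and Nordentoft \cite{KN}.

\subsection{Notation}

Let $\calO_Q$ be $\Z$ or $\F_q[t]$. Class groups are those of the integral closures of $\calO_Q$. We write $\Gamma_p$ for the Sylow $p$-subgroup of $\Gamma$, $\lambda$ for a uniformizer of $\calO$, and $e_p(x)=\exp(2\pi ix/p)$. For a place $v$, $G_v\subset G_Q$ is a decomposition group. For a set $S$ of places, $G_S$ is the Galois group of the maximal extension unramified outside $S$. Such sets will always contain $\infty$, and also $p$ if $Q=\Q$. We fix compatible roots of unity $\zeta_j\in\overline Q$ for $j\mid|\Gamma|$, and use $\zeta_p$ to identify the group $\mu_p$ with $\F_p$. For a finite Galois module $T$, put $T^*=\Hom(T,\overline Q^\times)$. We regard $\chi$ and $\chi'$ as characters of $G_Q$. From now on $m>1$.

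\section{Structure of $e\Cl(K)$ in terms of Selmer groups}\label{sec:selmer}

Let $W=(\operatorname{Frac}\calO/\calO)(\chi)$ and $V=W[\lambda]$. The group $G_\infty$ acts trivially on $V$, and on $V^*$ through a nontrivial character with values in $\F_p^\times$. So $H^0(Q,V^*)=0$, and $H^0(Q,V)=0$ because $\chi'\neq1$.

If $v$ is finite and $\chi$ is unramified at $v$, let $\calL_v\subset H^1(G_v,W)$ be the unramified subgroup. It is isomorphic to $W/(\Fr_v-1)W$, hence divisible. For all other $v$, let $\calL_v=0$. Let $\Sel(K)\subset H^1(Q,W)$ be the Selmer group defined by these conditions.

For finite $v$ we define a cocycle $z_v:G_v\to\calO(\chi)$ that is nonzero modulo $\lambda$. If $\chi|_{G_v}\neq1$, put $z_v=(\chi-1)/\lambda^b$ with $b$ maximal. Otherwise let $z_v$ be the unramified homomorphism sending Frobenius to $1$.

\begin{lemma}\label{lem:torsion}
The group $\Sel(K)[\lambda^N]$ consists of the classes of the cocycles $c:G_Q\to W[\lambda^N]$ that vanish on $G_\infty$ and satisfy $c|_{G_v}\in z_v\cdot W[\lambda^N]$ for all finite $v$.
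\end{lemma}

\begin{proof}
We have $H^1(Q,W[\lambda^N])=H^1(Q,W)[\lambda^N]$. The local condition is clear when $\chi|_{G_v}=1$. Otherwise $\calL_v=0$, and a coboundary $(\chi-1)a=z_v\cdot\lambda^ba$ has values in $W[\lambda^N]$ if and only if $\lambda^ba\in W[\lambda^N]$.
\end{proof}

Put $H_K=\Sel(K)[\lambda]$ and $d=d(K)=\dim_kH_K$. This is a Selmer group for $V$, with local conditions $\Lambda_\infty=0$ and $\Lambda_v=k\,z_v$. For finite $v$ we have $\dim\Lambda_v=\dim H^0(G_v,V)\leq1$, and $\Lambda_v$ is the unramified condition if $\chi$ is unramified at $v$ or $\chi'|_{G_v}\neq1$. Imposing the unramified condition at all finite $v$ gives $\Hom_\Gamma(\Cl(F),V)$, which has dimension $d_0$. So if $\omega$ is the number of primes ramified in $K$, then
\begin{equation}\label{eq:trivial}
|d-d_0|\leq\omega .
\end{equation}

Let $v$ be a finite prime, unramified in $F$, with $\Nm v\equiv1\bmod p$. We call $v$ \emph{active} if it splits completely in $F$, and \emph{silent} otherwise. At a silent prime all local cohomology of $V$ and $V^*$ vanishes. At an active prime $H^1(G_v,V)=\Hom(G_v,k)$ has dimension $2$.

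For a finite set $\Sigma$ of active primes, let $H_K^\Sigma$ be obtained from $H_K$ by dropping the conditions at $\Sigma$. Let $H^*_{K,\Sigma}\subset H^1(Q,V^*)$ be its dual Selmer group, and put $H^*_K=H^*_{K,\emptyset}$. The Greenberg--Wiles formula \cite[(8.7.9)]{NSW} gives
\begin{equation}\label{eq:GW}
\dim H_K^\Sigma-\dim H^*_{K,\Sigma}=|\Sigma|-1 .
\end{equation}
We also use Poitou--Tate duality in the following form \cite[Theorem 2.3.4]{MR1}. For two Selmer structures $\mathcal F\subset\mathcal F'$, the image of $H^1_{\mathcal F'}$ in $\bigoplus\mathcal F'_v/\mathcal F_v$ is the orthogonal complement of the image of the dual Selmer group of $\mathcal F$.

The ideal attached to $\gamma$ in the definition of $I_e$ is $(1-\chi(\gamma))$ if $\chi(\gamma)\neq1$, and $(|\gamma|)$ otherwise. Hence $I_e=(\varpi)$ is the ideal attached to some $\gamma_*\in\Gamma_p\setminus\{1\}$, and it contains $1-\chi(\gamma_*)$ and $|\gamma_*|$. We call a finite prime $v\nmid p$ \emph{special} if its inertia group in $\Gamma$ is $\langle\gamma_*\rangle$ and $\chi(G_v)\subset1+I_e$. Special primes are active.

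\begin{proposition}\label{prop:compare}
\begin{enumerate}
\item $e\Cl^\flat(K_\chi)\simeq\Sel(K)$. If $n=0$, then $e\Cl(F)\simeq\Sel(K)$.
\item $I_e\cdot e\Cl(K)$ is isomorphic to a submodule of $\Sel(K)$.
\item If $H^*_{K,\Sigma}=0$ for a set $\Sigma$ of special primes, then $I_e\cdot e\Cl(K)\simeq\Sel(K)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use repeatedly that a central element $\gamma$ of a group acts trivially on its cohomology, so that $1-\chi(\gamma)$ kills the cohomology of $W$. Since $\chi'\neq1$, we get $H^i(\Gamma,W)=0$ for all $i$, and $H^1(Q,W)=\Hom_\Gamma(G_K,W)$. So the Pontryagin dual of $e\Cl(K)$ is the Selmer group $\calM$ with local conditions $\calM_\infty=0$ and $\calM_v=H^1(D_v,W)$, where $D_v=\Gal(KQ_v^{\rm nr}/Q_v)$. A finite $\calO$-module is isomorphic to its dual, so $I_e\cdot e\Cl(K)\simeq\varpi\calM$.

The group $D_v$ is abelian. If $\chi$ is ramified at $v$, then $\calM_v$ is killed by some $1-\chi(\gamma)\neq0$, hence by $\varpi$. Otherwise $\calM_v/\calL_v$ is killed by the exponent of the inertia group. This group lies in $\ker\chi$, so its exponent divides $\varpi$. Thus $\varpi\calM_v=\calL_v$ for all $v$, which proves (2).

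For (1), apply the same description to $K_\chi$. At a ramified prime, $\chi(G_v)$ is a nontrivial cyclic group, so $H^1(\chi(G_v),W)=0$. Hence a class is locally trivial over $K_\chi$ if and only if it is locally trivial over $Q$. If $n=0$, the local condition at a prime ramified in $K_\chi=F$ is already zero.

For (3), let $\calN_v\subset H^1(G_v,W[\varpi])$ be the preimage of $\calM_v$. Its image under $\varpi/\lambda:W[\varpi]\to V$ contains $\Lambda_v$. If $v$ is special, then $D_v\simeq\langle\gamma_*\rangle\times\widehat\Z$ acts trivially on $W[\varpi]$, and $|\gamma_*|$ kills $W[\varpi]$. In this case $\Hom(D_v,W[\varpi])\subset\calN_v$ maps onto $H^1(G_v,V)$. So the $\lambda$-torsion of the dual Selmer group of $\calN$ lies in $H^*_{K,\Sigma}=0$, and this dual Selmer group vanishes. Let $S$ be finite and contain the ramified primes. By Poitou--Tate duality,
\[
H^2(G_S,W[\varpi])\hookrightarrow\bigoplus_{v\in S}H^2(G_v,W[\varpi]),\qquad
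H^1(G_S,W[\varpi])\twoheadrightarrow\bigoplus_{v\in S}H^1(G_v,W[\varpi])/\calN_v .
\]
Let $c\in\Sel(K)$, and write $c|_{G_v}=\varpi c_v$ with $c_v\in\calM_v$. The injection shows that $c=\varpi\tilde c$ with $\tilde c\in H^1(G_S,W)$. Each $\tilde c|_{G_v}-c_v$ comes from $H^1(G_v,W[\varpi])$, so the surjection lets us choose $\tilde c\in\calM$.
\end{proof}

\section{Preparation for counting}\label{sec:boxes}

Put $L=\log X$. A quantity is \emph{negligible} if it is $O(\exp(-L^c))$ for some $c>0$. It remains negligible after taking a fixed root or multiplying by $\exp((\log L)^{O(1)})$. Implied constants may depend on $Q$, $\Gamma$ and the fixed parameters, but not on $K$, $X$, or the boxes and strata defined below.

\subsection{Boxes}

By class field theory, a $\Gamma$-extension split at $\infty$ is a family of homomorphisms $\phi_\frakp:\calO_{Q,\frakp}^\times\to\Gamma$, almost all trivial, whose images generate $\Gamma$ and whose product is trivial on $\calO_Q^\times$. Let $g(\frakp)$ be the number of nontrivial $\phi_\frakp$, extended multiplicatively to squarefree ideals. We have $g(\frakp)<|\Gamma|$ unless $\frakp=(2)$. A nonnegative multiplicative function $f$ on squarefree ideals that is bounded on primes satisfies
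\begin{equation}\label{eq:HR}
\sum_{\Nm\mathfrak n\leq Y}f(\mathfrak n)\ll\frac{Y}{\log 2Y}\exp\Big(\sum_{\Nm\frakp\leq Y}\frac{f(\frakp)}{\Nm\frakp}\Big).
\end{equation}
See \cite[Theorem 2.14]{MV}; the proof for $\F_q[t]$ is the same. We claim that
\begin{equation}\label{eq:count}
\#\calA(X)\asymp\frac XL\exp\Big(\sum_{\Nm\frakp\leq X}\frac{g(\frakp)}{\Nm\frakp}\Big).
\end{equation}
Only the lower bound needs proof. Any family $(\phi_\frakp)$ can be made to satisfy the two global conditions by changing it at a fixed finite set of primes, because $\calO_Q^\times$ is a direct factor of the local units at $2$, respectively at $t$. Counting ideals $\mathfrak m\frakp$ prime to this set with $\Nm\mathfrak m\leq X^{1/3}<\Nm\frakp$ gives $\#\calA(X)\gg (X/L)\sum g(\mathfrak m)/\Nm\mathfrak m$. By Markov's inequality, the last sum is at least half of its Euler product over $\Nm\frakp\leq X^c$ for a small $c>0$. This proves \eqref{eq:count}.

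Fix $0<\theta\leq1/10$. A prime is \emph{small} if $\log\Nm\frakp\leq L^{4\theta}$, \emph{large} if $\log\Nm\frakp>L^{1-\theta}$, and \emph{medium} otherwise. Let $\omega'$ be the number of ramified primes that are small or large. A ramified prime is \emph{movable} if it is medium and its inertia group lies in $\ker\chi'$ and has order divisible by $p$. Every movable prime is active or silent.

We divide the medium primes into \emph{blocks}. Over $\F_q(t)$, a block consists of the primes of one degree. Over $\Q$, it consists of the primes in an invertible class modulo $2|\Gamma|$ and an interval $(y,y']$ with $y'/y-1\asymp L^{-|\Gamma|^2-10}$.

A \emph{mark} on $\frakp$ is a place $w$ of $\overline Q$ above $\frakp$. The marks on $\frakp$ carry a unique $G_Q$-invariant probability measure. If $\Nm\frakp\equiv1\bmod|\gamma|$, define
\[
\phi_{w,\gamma}(u)=\gamma^i\quad\text{when}\quad u^{(\Nm\frakp-1)/|\gamma|}\equiv\zeta_{|\gamma|}^i\bmod w .
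\]
Give each movable prime of $K$ a random mark $w_i$, for $1\leq i\leq s$. Its local homomorphism is $\phi_{w_i,\gamma_i}$ for a unique $\gamma_i$. A \emph{box} is obtained by fixing the local homomorphisms at the ramified primes that are not movable, together with the list of the $\gamma_i$ and of the blocks of the $w_i$. We call the $w_i$ its \emph{coordinates}.

The restriction of $\phi_{w,\gamma}$ to $\calO_Q^\times$ depends only on $\gamma$ and the block. So on a box contained in $\calA(X)$, the coordinates are independent uniform marks from their blocks, conditioned on all the ramified primes being distinct. A random coordinate lies above one of $L^{O(1)}$ given primes with negligible probability, and we ignore such coincidences from now on. On a box, $F$ is constant and
\[
\chi=\chi_0\prod_i\tau_{w_i},
\]
where $\chi_0$ is constant. Here $\tau_{w_i}:G_Q\to\mu_{p^n}\subset\calO^\times$ is the character that is split at $\infty$, unramified away from $w_i$, and given there by $\chi\circ\phi_{w_i,\gamma_i}$. It exists because $p\nmid|\calO_Q^\times|$.

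\subsection{Equidistribution of Frobenius elements}

Fix a constant $C$, large in terms of $\Gamma$ and of the integers that are fixed in each application below. A function $f$ on $G_Q$ with $|f|\leq1$ is \emph{admissible} if it factors through a Galois extension of degree at most $C$ with $\rDisc\leq X^C$, which is tame if $Q=\F_q(t)$.

Over $\Q$ we use the following theorem of Lemke Oliver and Smith \cite[Definition 1.8, Theorem 1.9]{LOS}. Let $0<\epsilon<1$. Call a nontrivial Galois extension of $\Q$, of degree $D$ and absolute discriminant $\Delta_0$, \emph{$\epsilon$-good} if all its faithful irreducible characters $\vartheta$ satisfy
\begin{equation}\label{eq:LOS}
\Big|\sum_{\ell\leq y}\vartheta(\Fr_\ell)\Big|\leq\frac y{\log y}\exp\Big(-\min\Big(\frac{\sqrt\epsilon}{18},\frac1{29\sqrt D}\Big)\sqrt{\log y}\Big)\quad\text{for } y\geq(\log\Delta_0)^{2+D/(2\epsilon)} .
\end{equation}
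Then, uniformly in $\epsilon$ and for large $\Delta$, at most $\Delta^{2\epsilon}(\log\Delta)^{O_D(1)}$ Galois fields of degree at most $D$ and discriminant at most $\Delta$ fail to be $\epsilon$-good. We take $\epsilon=L^{-2\theta}$. A box over $\Q$ is \emph{exceptional} if one of its large primes ramifies in a Galois field of degree at most $2|\Gamma|^2C$, with $\rDisc\leq X^{3C}$, that is not $\epsilon$-good. No box over $\F_q(t)$ is exceptional.

The \emph{anchors} of a box are its large ramified primes if $Q=\Q$, and all its ramified primes that are not movable if $Q=\F_q(t)$. Let $\calI\subset G_Q$ be the closed normal subgroup generated by the inertia groups at the anchors. Put $E=Q(\mu_{2|\Gamma|})$, so that $\calI\subset G_E$, and put
\[
\calJ=\calI\cap \overline{G_E^{p^n}[G_E,G_E]} .
\]
Then $\chi'(\calJ)=\chi'(\calI)$, and every $\tau_w$ is trivial on $\calJ$.

\begin{definition}
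A box is \emph{regular} if it lies in $\calA(X)$, is not exceptional, and satisfies $\omega\leq(\log L)^2$ and $\chi'(\calI)=\chi'(\Gamma)$. It is \emph{typical} if moreover $\calI$ surjects onto $\Gamma$, $\omega'\leq10|\Gamma|\theta\log L$, and each $\gamma\in\Gamma_p\setminus\{1\}$ occurs at least $\log L/(4|\Gamma|)$ times among the $\gamma_i$.
\end{definition}

\begin{lemma}\label{lem:typical}
The box of $K$ is typical with probability $1-O(L^{-c})$, where $c=c(\Gamma,\theta)>0$. Over $\F_q(t)$ it is regular with probability $1-O_A(L^{-A})$ for every $A$. For fixed $z\geq1$,
\begin{equation}\label{eq:omega}
\EE_Xz^\omega\ll L^{(z-1)|\Gamma|},\qquad\EE_Xz^{\omega'}\ll L^{5\theta(z-1)|\Gamma|}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $\nu$ counts the ramified primes $\frakp$ whose marked local data lie in a prescribed set of mass $\kappa(\frakp)\le g(\frakp)$. By \eqref{eq:HR} and \eqref{eq:count},
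\[
\EE_Xz^\nu\ll\exp\Big((z-1)\sum_{\Nm\frakp\le X}\kappa(\frakp)/\Nm\frakp\Big)
\]
for fixed $z\geq0$. This gives \eqref{eq:omega}, and taking $z=2$ there handles the conditions on $\omega$ and $\omega'$. The primes with $\Nm\frakp\equiv1\bmod|\gamma|$ have density at least $1/|\Gamma|$. So $z=1/2$ handles the condition on the $\gamma_i$, and $z=0$ shows that each nontrivial $\langle\gamma\rangle$ is the inertia group of a large prime with probability $1-O(L^{-\theta/|\Gamma|})$. Over $\F_q(t)$ the other conditions for regularity are automatic.

Over $\Q$, $\rDisc$ varies on a box by a factor $1+O(L^{-|\Gamma|^2-9})$. By Cauchy--Schwarz and \eqref{eq:HR}, the boxes not contained in $\calA(X)$ have probability $O(L^{-1})$. At most $\exp(O(L^{1-2\theta}))$ large primes can make a box exceptional, and each of them ramifies in $K$ with probability $O(L\exp(-L^{1-\theta}))$.
\end{proof}

A \emph{symbol condition} on a coordinate $w$ prescribes $\tau_w(\Fr_v)$ for all $v$ in a set of finite primes whose norms have product at most $X^C$.

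\begin{lemma}\label{lem:cheb}
Let $w$ be a coordinate of a regular box and let $f$ be admissible.
\begin{enumerate}
\item For $z\in\calI$, $\EE\big(f(z\Fr_w)-f(\Fr_w)\big)$ is negligible.
\item For $z\in\calJ$ and a symbol condition $Y$, $\EE\,1_Y(w)\big(f(z\Fr_w)-f(\Fr_w)\big)$ is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
The value $\tau_w(\Fr_v)$ is a power residue symbol at $w$ of a generator of $v$. So $1_Y$ is an average of constants of modulus $1$ times characters of $\Fr_w(y^{1/p^b})/y^{1/p^b}$. Here $b\leq n$, and $y\in Q^\times$ is supported on the primes in the condition. These functions of $\Fr_w$ are invariant under $\calJ$. The congruence defining a block over $\Q$ is invariant under $\calI$.

In both cases we are therefore reduced to averaging a bounded function, on a Galois group of order at most $2|\Gamma|^2C$, that has mean zero on each coset of $\calI$. Averaging over the mark makes it a class function. This is a bounded combination of irreducible characters that are nontrivial on $\calI$, that is, ramified at an anchor.

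Over $\Q$, the field cut out by such a character is $\epsilon$-good. Since $\log y\geq L^{4\theta}$, the bound \eqref{eq:LOS} saves $\exp(-L^\theta/18)$, whereas the block contains $yL^{-O(1)}$ primes. Over $\F_q(t)$, such a character is tame and has no geometric invariants, so its sum over the primes of degree $j$ is $O(Lq^{j/2})$ by Weil's theorem.
\end{proof}

In particular, the values $\chi'(\Fr_{w_i})$ are independent and uniform in $\mu_m$, up to a negligible error. Chernoff's inequality gives the following.

\begin{corollary}\label{cor:many}
On a typical box, with probability $1-O(L^{-c})$ for some $c=c(\Gamma)>0$, each $\gamma\in\Gamma_p\setminus\{1\}$ occurs for at least $4\delta\log L$ active coordinates and at least $4\delta\log L$ silent coordinates.
\end{corollary}

We will subdivide regular boxes as follows. Condition on the values $\chi'(\Fr_{w_i})$, and depending on these values fix some of the coordinates. Call the others \emph{free}. Let $S$ consist of the ramified primes that are not free, together with $\infty$, and $p$ if $Q=\Q$. Condition on $\tau_{w_i}|_{G_v}$ for all free $i$ and all $v\in S$. Each free coordinate then ranges independently over a set $Y_i$ of marks, and $\chi|_{G_v}$ is constant for $v\in S$.

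We call the result a \emph{stratum} if each $Y_i$ has measure at least $\exp(-(\log L)^4)$ in its block. There are $\exp(O((\log L)^2))$ possibilities for each $Y_i$ and for the set of free indices. So the strata cover the box up to probability $O(\exp(-(\log L)^3))$. On a stratum, Lemma \ref{lem:cheb}(2) remains true for $z\in\calJ\cap\ker\chi'$. We will use it in the following form:
\begin{equation}\label{eq:cancel}
\parbox{0.86\textwidth}{if $f$ is admissible and $f(zg)=e_p(a)f(g)$ for all $g$, where $z\in\calJ\cap\ker\chi'$ and $a\neq0$, then $\EE\,1_Y(w)f(\Fr_w)$ is negligible for every symbol condition $Y$.}
\end{equation}
The next lemma supplies the elements $z$.

\begin{lemma}\label{lem:cocycles}
Fix a regular box. Let $A=k[\epsilon_1,\dots,\epsilon_j]/(\epsilon_1^2,\dots,\epsilon_j^2)$ with $j\geq0$. Let $\xi:G_Q\to A^\times$ lift $\chi'$, be trivial on $G_\infty$, and have values that generate the ring $A$. Put $T=A(\xi)$ and $G'=G_E\cap\ker\xi$. If $c_1,\dots,c_r\in H^1(Q,T)$ are $A$-linearly independent, and so are $c_1^*,\dots,c^*_{r'}\in H^1(Q,T^*)$, then the homomorphism
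\[
(c,c^*):\calJ\cap G'\longrightarrow T^r\times(T^*)^{r'}
\]
is surjective.
\end{lemma}

\begin{proof}
The ring $A$ is Gorenstein, so $T^*$ is also free of rank one. Choose $\sigma\in\calI$ with $\chi'(\sigma)\neq1$. Then $\sigma-1$ is invertible on $T$ and $T^*$. Since $G_Q/G'$ is abelian, restriction to $G'$ is injective on $H^1$.

The image of $G'$ under $(c,c^*)$ is a Galois submodule. The action of $G_\infty$ shows that it is the product of its two projections. Each projection is an $A$-submodule on which no nonzero $A$-linear form vanishes, so it is everything. Finally, for $g\in G'$ the element $\sigma g\sigma^{-1}g^{-1}$ lies in $\calJ\cap G'$ and maps to $(\sigma-1)(c(g),c^*(g))$.
\end{proof}

\section{Distribution of the rank}\label{sec:rank}

In this section $e$ is mixed. Consider a stratum with $s$ free coordinates, all active. Let $I_0$ be the set of free indices for which $\chi(\gamma_i)$ has order $p^n$, and put $s_0=|I_0|$. Let $H\subset H^1(Q,V)$ be defined by $\Lambda_v$ for $v\in S$ and by the unramified condition elsewhere. It is constant on the stratum. Put $h=\dim H$. As in \eqref{eq:GW}, the dual Selmer group $H^*$ has dimension $h+1$.

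\begin{proposition}\label{prop:rank}
Assume $h\leq2(\log L)^2$.
\begin{enumerate}
\item For fixed $r$, we have $\EE|k|^{rd}\ll|k|^{2rh}$.
\item Assume $s_0\geq h+(\log L)^{1/3}$ and fix $t\geq0$. Let $\Sigma$ be a set of $t$ free coordinates, chosen as a function of the characters $\chi|_{G_{w_i}}$. There is an event $\calG$ of probability $1-O(s^t|k|^{h-s_0})$ such that, for each fixed $r$,
\[
\EE\big[1_\calG\,\#\Inj(k^r,H_K^\Sigma)\big]=|k|^{r(t-1)}+o(1).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume $s\geq1$.

\emph{Step 1: linear equations.} For an active mark $w$, choose a Frobenius element $\Fr_w\in G_w$ and an inertia element $\sigma_w$ that multiplies the $p$th root of a uniformizer by $\zeta_p$. Identify $V$ and $V^*$ with $k$, paired by $\Tr_{k/\F_p}(xy)$. The local Tate pairing is
\begin{equation}\label{eq:tate}
\pm\Tr\big(c(\Fr_w)c^*(\sigma_w)-c(\sigma_w)c^*(\Fr_w)\big),
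\end{equation}
with a sign independent of $w$. We make all choices so that the data attached to $w$ depend only on its restriction to $FE$.

Let $a_w:H\to k$ and $b_w:H^*\to k$ be evaluation at $\Fr_w$. By Lemma \ref{lem:cocycles} and \eqref{eq:cancel}, the value of $a_w$ or $b_w$ on a given nonzero class is uniform in $k$, up to a negligible error. So we can fix a set $\frakA$ of $h+1$ active marks, on distinct medium primes outside $S$, whose forms $b_w$ are a basis of the dual of $H^*$.

By Poitou--Tate duality, dropping the conditions at $\frakA$ does not enlarge $H$. Moreover, for every other active $w$ outside $S$ there is a class $c_w$ with $c_w(\sigma_w)=1$ that satisfies the conditions defining $H$ away from $\frakA\cup\{w\}$. The classes that satisfy these conditions away from the free coordinates are exactly
\[
x+\sum_iu_ic_{w_i},\qquad x\in H,\quad u\in k^s,\quad\sum_iu_ib_{w_i}=0 .
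\]
Let $I$ be the set of $i$ for which the line $\Lambda_{w_i}$ is ramified. It contains $I_0$. For $i\notin I$ the local condition at $w_i$ is $u_i=0$. For $i\in I$ it is
\begin{equation}\label{eq:row}
a_{w_i}(x)+\kappa_iu_i+\sum_{j\neq i}C_{ij}u_j=0,\qquad C_{ij}:=c_{w_j}(\Fr_{w_i}),
\end{equation}
where $\kappa_i$ is determined by $c_{w_i}(\Fr_{w_i})$ and $\chi|_{G_{w_i}}$.

\emph{Step 2: the off-diagonal entries.} Divide the stratum into \emph{cells} by fixing
\[
a_{w_i},\quad b_{w_i},\quad c_{w_i}(\Fr_{w_i}),\quad\tau_{w_i}(\sigma_{w_i}),\quad\chi_0(\Fr_{w_i}),\quad\tau_{w_j}(\Fr_{w_i})
\]
for all free $i$ and $j$. Here $\chi_0$ includes the contribution of the fixed coordinates. The cell determines $I$, $\Sigma$ and the $\kappa_i$. We claim that, up to a negligible error in total variation, the array $(C_{ij})_{i\neq j}$ is uniform and independent of the cell.

There are $\exp((\log L)^{O(1)})$ cells and arrays. So it suffices to show that the indicator of a cell times a nontrivial additive character of the array has negligible mean. Fix all but two suitable coordinates $w$ and $w'$. The mean becomes $\EE f_1(w)f_2(w')\mathcal K(w,w')$, where $|f_1|,|f_2|\leq1$, the form $a_w$ is constant on the support of $f_1$, and
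\[
\mathcal K(w,w')=1_{\tau_w(\Fr_{w'})=y}\,1_{\tau_{w'}(\Fr_w)=y'}\,e_p\big(\Tr(\alpha c_w(\Fr_{w'})+\beta c_{w'}(\Fr_w))\big)
\]
with $(\alpha,\beta)\neq(0,0)$. By Cauchy--Schwarz it is enough to bound $\EE_{w'}\mathcal K(v_1,w')\overline{\mathcal K(v_2,w')}$ for marks $v_1,v_2$ on distinct primes with $a_{v_1}=a_{v_2}$.

By Poitou--Tate duality, there is $c^*\in H^1(Q,V^*)$ with $c^*(\sigma_{v_1})=1$ and $c^*(\sigma_{v_2})=-1$, which is trivial at $\frakA$ and satisfies the conditions defining $H^*$ at all other places. Global reciprocity for $c_{w'}\cup c^*$ and \eqref{eq:tate} give
\[
c_{w'}(\Fr_{v_1})-c_{w'}(\Fr_{v_2})=c^*(\Fr_{w'}).
\]
Put $c=c_{v_1}-c_{v_2}$. The function of $w'$ to be averaged is the product of a symbol condition, a $\calJ$-invariant admissible function of $\Fr_{w'}$, and $e_p\big(\Tr(\alpha c(\Fr_{w'})+\beta c^*(\Fr_{w'}))\big)$. The classes $c$ and $c^*$ are nonzero because they ramify at $v_1$. Lemma \ref{lem:cocycles} and \eqref{eq:cancel} now prove the claim.

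\emph{Step 3: moments.} The random variables in the proposition are at most $\exp(O((\log L)^2))$. So we may fix a cell and treat the $C_{ij}$ as independent and uniform. Let
\[
U=\Big\{(x,u)\in H\oplus k^{I\cup\Sigma}:\sum u_ib_{w_i}=0\Big\},\qquad\nu=|I\setminus\Sigma|.
\]
Then $H_K^\Sigma\subset U$ is cut out by the $\nu$ equations \eqref{eq:row} with $i\in I\setminus\Sigma$.

Let $\iota:k^r\to U$ be linear, with $u\circ\iota$ injective. The $i$th equation holds on the image of $\iota$ with probability $|k|^{-r}$ if $u\circ\iota$ stays injective after the $i$th coordinate is deleted. For the other indices, of which there are at most $r$, the probability is at most $|k|^{1-r}$. The equations are independent. So $\iota$ maps into $H_K^\Sigma$ with probability at most $|k|^{r-r\nu}$. The probability is exactly $|k|^{-r\nu}$ if $u\circ\iota$ sends every nonzero vector to a vector with at least two nonzero coordinates.

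For (1), take $\Sigma=\emptyset$. There are at most $|k|^{r(h+\nu)}$ maps $\iota$, so $\EE|u(H_K)|^r\ll|k|^{rh}$. Since $|H_K|\leq|k|^h|u(H_K)|$, (1) follows.

For (2), let $\calG$ be the event that the $b_{w_i}$ with $i\in I_0$ have no common nonzero kernel vector, and that the same holds for the $a_{w_i}$ after any $t$ indices are removed from $I_0$. It is a union of cells. A union bound over $H$ and $H^*$ gives the stated probability. On $\calG$ we have $\dim U=\nu+t-1\geq s_0-1$, and $u$ is injective on $H_K^\Sigma$. At most $(s+1)|k|^{h+1}$ vectors of $U$ have $u$ supported on at most one index. So the proportion of maps $\iota$ that send a nonzero vector to one of these is $O(s|k|^{h-s_0})$. The expected number of injections on a cell in $\calG$ is therefore
\[
|U|^r|k|^{-r\nu}\big(1+O(s|k|^{h-s_0})\big)=|k|^{r(t-1)}+o(1).\qedhere
\]
\end{proof}

Let $\mu_j$ be the $\mu$-measure of the set of modules of rank $j$. The moments of $\mu$ are $1/|M|$ \cite[Proposition 12.1]{Liu}. Convergence of the moments $\EE\#\Inj(k^r,k^d)$ to $|k|^{-r}$ for all $r$ implies convergence in distribution; see for instance \cite{SW}. So, under the assumptions of (2), the case $t=0$ gives
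\begin{equation}\label{eq:ranklaw}
\PP(d=j)=\mu_j+o(1),
\end{equation}
uniformly in the stratum. The case $r=1$, combined with \eqref{eq:GW}, gives
\begin{equation}\label{eq:dualzero}
\PP(H^*_{K,\Sigma}\neq0)\leq|k|^{1-t}+o(1).
\end{equation}

\section{Selmer complexes and presentations}\label{sec:matrices}

In this section $e$ is again mixed. Fix $\gamma_\circ\in\Gamma_p$ such that $\zeta=\chi(\gamma_\circ)$ has order $p^n$, and take $\lambda=\zeta-1$. For a coordinate $w$ of type $\gamma_\circ$, write $\tau_w=\zeta^{\psi_w}$. Put $\calO_N=\calO/\lambda^N$.

\begin{proposition}\label{prop:higher}
Fix $N\geq2$ and $d\geq0$. Consider a stratum $Y=Y_1\times\dots\times Y_{N-1}$ whose free coordinates are silent and of type $\gamma_\circ$. Then $d(K)$ is constant on $Y$. If it equals $d$, then up to a negligible error $\Sel(K)[\lambda^N]$ is distributed as the kernel of a uniformly random element of $\lambda\Mat_{(d+1)\times d}(\calO_N)$.
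\end{proposition}

\subsection{Preparation for the proof}

Write $\chi_x$ for the character attached to $x\in Y$, and fix $x_*\in Y$. Let $\frakS$ consist of $S$ and all primes below the $Y_i$. Let $\Delta$ be the finite abelian $p$-group cut out by the characters $\chi_x/\chi_{x_*}$. For $v\in S$, the group $G_v$ has trivial image in $\Delta$. The ring $R=\calO_N[\Delta]$ is local and carries the character $\xi(g)=\chi_{x_*}(g)[g]$. Each $x\in Y$ defines a homomorphism $\ev_x:R\to\calO_N$ with $\ev_x\circ\xi=\chi_x$.

We define subcomplexes $U_v$ of the complexes $C^\bullet(G_v,R(\xi))$ of continuous cochains. For finite $v\in S$, let $U_v$ consist of $C^0$ in degree $0$ and $Rz_v$ in degree $1$. Let $U_\infty=C^0$, and let $U_v=0$ for $v\in\frakS\setminus S$. Put
\[
\mathcal C=\operatorname{Cone}\Big(C^\bullet(G_\frakS,R(\xi))\to\bigoplus_{v\in\frakS}C^\bullet(G_v,R(\xi))/U_v\Big)[-1],
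\]
with differential $\partial(y,(u_v))=(\partial y,(y|_{G_v}-\partial u_v))$. This is a complex of free $R$-modules, because each $z_v$ takes a unit value. Its formation commutes with passage to quotient rings.

Let $A$ be $R/\ker\ev_x$ or one of the $k$-algebras in Lemma \ref{lem:cocycles} that occurs as a quotient of $R$, and put $T=A(\xi)$. The local complexes at $v\in\frakS\setminus S$ are acyclic, since these primes are silent. So $H^1(\mathcal C\otimes A)$ is the subgroup of $H^1(G_\frakS,T)$ defined by the conditions $Az_v$ at finite $v\in S$ and $0$ at $\infty$.

Taking all $U_v=0$ would give compactly supported cohomology $H^i_c(G_\frakS,T)$. Therefore $H^2(\mathcal C\otimes A)$ is the quotient of $H^2_c$ by the images of the $Az_v$, and $H^i(\mathcal C\otimes A)=H^i_c$ for $i\geq3$. When $pT=0$ and $i\geq2$, cup product gives a perfect pairing
\begin{equation}\label{eq:duality}
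H^i_c(G_\frakS,T)\times H^{3-i}(G_\frakS,T^*)\longrightarrow H^3_c(G_\frakS,\mu_p)\simeq\F_p .
\end{equation}
The last isomorphism sends $(0,(y_v))$ to $\pm\sum\inv_v y_v$. See \cite[\S5.4]{Nek} and \cite[II.3.3]{Milne}. These groups and pairings do not depend on the choice of decomposition groups.

It follows that $\mathcal C\otimes k$ has cohomology only in degrees $1$ and $2$, where it is $H_K$ and the dual of $H_K^*$. So $d(K)$ is constant on $Y$; assume that it equals $d$. Over an Artinian local ring, a bounded below complex of free modules is the sum of a contractible complex and one whose differentials vanish modulo the maximal ideal. We can therefore fix a homotopy equivalence
\[
\mathcal C\simeq\big[R^d\xrightarrow{\ \sfM\ }R^{d+1}\big],
\]
in degrees $1$ and $2$, where $\sfM$ has entries in the maximal ideal. By Lemma \ref{lem:torsion}, the kernel of $\ev_x\sfM$ is $\Sel(K)[\lambda^N]$ for the field $K$ at $x$.

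\subsection{Proof of Proposition \ref{prop:higher}}

Choose $P\in\GL_{d+1}(R)$ and $P'\in\GL_d(R)$ uniformly and independently of $x$. Replacing $\sfM$ by $P\sfM P'$ does not change the isomorphism class of the kernel. So it suffices to show that
\begin{equation}\label{eq:fourier}
\EE_{P,P',x}\,\Theta\big(\ev_x(P\sfM P')\big)
\end{equation}
is negligible for each nontrivial character $\Theta$ of $\lambda\Mat_{(d+1)\times d}(\calO_N)$. Let $j\geq1$ be maximal such that $\Theta$ is nontrivial on multiples of $\lambda^j$. Then $\Theta(\lambda^jZ)=e_p(\Tr\tr(BZ))$ for a nonzero $B\in\Mat_{d\times(d+1)}(k)$.

\emph{Step 1: differences.} Fix the coordinates with index greater than $j$. Applying Cauchy--Schwarz $j$ times (the Gowers box inequality) bounds the $2^j$th power of the absolute value of \eqref{eq:fourier} by
\begin{equation}\label{eq:box}
\EE_{P,P'}\,\EE_{w_1,w_1',\dots,w_j,w_j'}\,\Theta\Big(\sum_x\pm\ev_x(P\sfM P')\Big).
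\end{equation}
Here $w_i,w_i'\in Y_i$ are independent, and the sum is the alternating sum over the vertices of the cube $\prod_i\{w_i,w_i'\}$. We may assume that these marks lie on $2j$ distinct primes.

Put $\eta_i=\psi_{w_i'}-\psi_{w_i}\bmod p$. These are independent characters $\Delta\to\F_p$, so
\[
\pi:R\longrightarrow k[\epsilon_1,\dots,\epsilon_j]/(\epsilon_1^2,\dots,\epsilon_j^2),\qquad[g]\longmapsto\prod_i(1+\eta_i(g)\epsilon_i),
\]
is surjective. For $g\in\Delta$ we have
\[
\sum_x\pm\ev_x[g]=\ev_{(w_1,\dots,w_j)}[g]\prod_i\big(\zeta^{(\psi_{w_i'}-\psi_{w_i})(g)}-1\big)\equiv\lambda^j\prod_i\eta_i(g)\pmod{\lambda^{j+1}}.
\]
So the alternating sum in \eqref{eq:box} is, modulo $\lambda^{j+1}$, equal to $\lambda^j$ times the coefficient of $\epsilon_1\cdots\epsilon_j$ in $\pi(P\sfM P')$.

\emph{Step 2: averaging over bases.} Let $A$ be the $k$-subalgebra generated by $\epsilon_1,\dots,\epsilon_{j-1}$. Let $\tp:A\to\F_p$ be the trace of the coefficient of $\epsilon_1\cdots\epsilon_{j-1}$. The pairing $\tp(ab)$ is perfect. Write
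\[
\pi(\sfM)=\sfM_0+\epsilon_j\sfM_1,\qquad\pi(P)=(1+\epsilon_jZ)P_0,\qquad\pi(P')=P_0'(1+\epsilon_jZ'),
\]
with matrices over $A$. Since $\pi$ is surjective, $P_0,P_0',Z,Z'$ are uniform and independent, whatever the cube is. The matrix $\sfM_0$ does not depend on $(w_j,w_j')$. The coefficient of $\epsilon_j$ in $\pi(P\sfM P')$ is
\[
P_0\sfM_1P_0'+ZP_0\sfM_0P_0'+P_0\sfM_0P_0'Z' .
\]
Put $B'=P_0'BP_0$. The average over $Z$ and $Z'$ vanishes unless $\sfM_0B'=0$ and $B'\sfM_0=0$, and in that case it equals $e_p(\tp\tr(B'\sfM_1))$. These two conditions do not involve $(w_j,w_j')$. We fix $P_0$, $P_0'$ and the first $j-1$ pairs so that they hold, and we also fix $w_j$. It remains to show that $e_p(\tp\tr(B'\sfM_1))$ has negligible mean over $w:=w_j'$.

\emph{Step 3: reduction to a function of Frobenius.} Write $B'=\sum_{i=1}^rb_i\ell_i$, where $r=\operatorname{rank}B\geq1$, the columns $b_i$ are part of a basis of $A^d$, and the rows $\ell_i$ are part of a basis of the dual of $A^{d+1}$. Then $\sfM_0b_i=0$ and $\ell_i\sfM_0=0$. Put $\xi_0=\chi'\prod_{i<j}(1+\eta_i\epsilon_i)$ and $T=A(\xi_0)$. The values of $\xi_0$ generate $A$.

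The $b_i$ correspond to $A$-linearly independent classes in $H^1(\mathcal C\otimes A)$. Represent them by cocycles $(c_i,(t_{i,v}))$, where $c_i|_{G_v}=\partial t_{i,v}$ for $v\in\frakS\setminus S$. By \eqref{eq:duality}, the forms $\tp\circ\ell_i$ on $H^2(\mathcal C\otimes A)$ are given by $A$-linearly independent classes $c_i^*\in H^1(G_\frakS,T^*)$, orthogonal to $Az_v$ at all finite $v\in S$. Neither $c_i$ nor $c_i^*$ depends on $w$.

The class of $\sfM_1b_i$ in the cokernel of $\sfM_0$ is the image of $b_i$ under the connecting map for $0\to A\to A[\epsilon_j]\to A\to0$. The character over $A[\epsilon_j]$ is $\xi_0(1+\eta_j\epsilon_j)$, and $\eta_j$ vanishes on $G_v$ for $v\in S$. So this class is represented by the compactly supported cocycle
\[
\big(\eta_j\cup c_i,\ (-\eta_j\cup t_{i,v})_{v\in\frakS\setminus S}\big).
\]

Let $S'$ consist of $S$ and the primes below the first $j-1$ pairs. The cocycles $c_i$ and $c_i^*$ are locally trivial at silent primes, so they factor through $G_{S'}$. The class of $\sum c_i\cup c_i^*$ in $H^2(G_{S'},\mu_p)$ is everywhere locally trivial, and hence zero because $\calO_Q$ is a principal ideal domain. Write $\sum c_i\cup c_i^*=\partial\beta$ with $\beta:G_{S'}\to\mu_p$. Take the cup product of the cocycle above with $c_i^*$, sum over $i$, and add the coboundary of $(\eta_j\cup\beta,0)$. We obtain
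\begin{equation}\label{eq:local}
\tp\tr(B'\sfM_1)=\pm\sum_{v\in\frakS\setminus S}\inv_v(\eta_j\cup\beta_v),\qquad\beta_v:=\beta-\sum_it_{i,v}\cup c_i^*\in Z^1(G_v,\mu_p).
\end{equation}

Outside $S'\cup\{w_j,w\}$ both $\eta_j$ and $\beta_v$ are unramified, so the term vanishes. The terms at $w_j$ and at $S'\setminus S$ depend on $w$ only through the boundedly many symbols $\tau_w(\Fr_v)$. At $w$, we use the decomposition group of the mark. The cocycle $\beta_w$ is unramified, so the term is $\pm\Phi(\Fr_w)$ with a fixed sign, where
\[
\Phi(g)=\beta(g)-\sum_i\big\langle(\xi_0(g)-1)^{-1}c_i(g),\,c_i^*(g)\big\rangle\qquad\text{for }\chi'(g)\neq1 .
\]

\emph{Step 4: cancellation.} The equation defining $\beta$ reads
\begin{equation}\label{eq:beta}
\beta(gg')=\beta(g)+g\beta(g')-\sum_i\langle c_i(g),g\,c_i^*(g')\rangle .
\end{equation}
Let $G'=G_E\cap\ker\xi_0$, and let $G''\subset G'$ be the kernel of $(c,c^*)$. By \eqref{eq:beta}, $\beta$ restricts to an equivariant homomorphism $G''\to\mu_p$, and $\Phi(zg)=\beta(z)+\Phi(g)$ for $z\in G''$. So $\Phi$ factors through a quotient of $G_{S'}$ of order bounded in terms of $\Gamma$, $d$ and $N$. Thus $f=1_{\chi'\neq1}\,e_p(\pm\Phi)$ is admissible.

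By Lemma \ref{lem:cocycles}, there are $g_1,g_2\in\calJ\cap G'$ with $c(g_2)=0$ and $\sum_i\langle c_i(g_1),c_i^*(g_2)\rangle\neq0$. Their commutator $z=g_1g_2g_1^{-1}g_2^{-1}$ lies in $\calJ\cap G''$, and \eqref{eq:beta} gives $\beta(z)=\beta(g_1g_2)-\beta(g_2g_1)\neq0$. Split the average over $w$ according to the symbols in \eqref{eq:local} and apply \eqref{eq:cancel}. This completes the proof.\qed

\begin{corollary}\label{cor:higher}
Let $e$ be mixed and let $M$ have rank $j$. Then, without any hypothesis,
\[
\PP_X(\Sel(K)\simeq M)=\frac{\mu(M)}{\mu_j}\,\PP_X(d=j)+o(1).
\]
\end{corollary}

\begin{proof}
Choose $N\geq2$ with $\lambda^{N-1}M=0$. Then $\Sel(K)\simeq M$ if and only if $\Sel(K)[\lambda^N]\simeq M$. By Lemma \ref{lem:typical} and Corollary \ref{cor:many}, all but $o(1)$ of the measure decomposes into strata as in Proposition \ref{prop:higher}. The kernel of a matrix over $\calO_N$ is isomorphic to the cokernel of its transpose. A Haar random $j\times(j+1)$ matrix over $\calO$ has cokernel $M$ with probability
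\[
\frac{\#\Sur(\calO^j,M)}{|\Aut M|\,|M|^{j+1}}\prod_{i=2}^{j+1}(1-|k|^{-i}).
\]
Among modules of rank $j$ this is proportional to $\mu(M)$. Finally, the cokernel has rank $j$ exactly when the matrix is divisible by $\lambda$.
\end{proof}

\section{Proofs of Theorems \ref{thm:B}, \ref{thm:C} and \ref{thm:D}}\label{sec:proofs}

In this section we take $\theta=\delta/(10|\Gamma|)$.

\begin{proof}[Proof of Theorem \ref{thm:B}(1)]
By Lemma \ref{lem:typical} and \eqref{eq:H}, we may work on a typical box with $d_0\leq\delta\log L$. Fix the silent coordinates and leave all the active ones free. At a medium prime in $S$, either $\chi$ is unramified or $\chi'$ is locally nontrivial, so $\Lambda_v$ is the unramified condition. Hence
\begin{equation}\label{eq:h}
h\leq d_0+\omega' ,
\end{equation}
and so $h\leq2\delta\log L$. By Corollary \ref{cor:many} we may assume $s_0\geq4\delta\log L$. Now \eqref{eq:ranklaw} gives $\PP_X(d=j)\to\mu_j$, and Corollary \ref{cor:higher} gives
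\begin{equation}\label{eq:sellaw}
\PP_X(\Sel(K)\simeq M)\longrightarrow\mu(M).
\end{equation}

Next we show that the number of special coordinates tends to infinity in probability. On a typical box, fix all coordinates with $\gamma_i\neq\gamma_*$. The character $\chi\bmod I_e$ is then constant, since $\chi(\gamma_*)\in1+I_e$. The group $\calI$ surjects onto its image. By Lemma \ref{lem:cheb}(1), the remaining coordinates are special independently, each with probability at least $1/|\Gamma|-o(1)$. There are at least $\log L/(4|\Gamma|)$ of them.

Fix $t$ and return to the strata of the first paragraph. Let $\Sigma$ consist of the first $t$ special coordinates if there are that many, and of the first $t$ free coordinates otherwise. By \eqref{eq:dualzero} and Proposition \ref{prop:compare}(3), we have $I_e\cdot e\Cl(K)\simeq\Sel(K)$ with probability at least $1-|k|^{1-t}-o(1)$. Letting $t\to\infty$ and using \eqref{eq:sellaw} proves \eqref{eq:prob}.
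\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}(2)]
Here $\chi=\chi'$ is constant on each box, $\dim H_K^*=d_0+1$, and every active coordinate of type $\gamma_*$ is special. Let $\Sigma$ be the set of these coordinates. We may assume $d_0\leq\delta\log L$ and $|\Sigma|\geq4\delta\log L$. By Lemma \ref{lem:cocycles} and \eqref{eq:cancel}, a given nonzero class in $H_K^*$ is trivial at all of $\Sigma$ with probability $O(|k|^{-|\Sigma|})$. So $H^*_{K,\Sigma}=0$ with probability $1-o(1)$. Now apply parts (1) and (3) of Proposition \ref{prop:compare}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
On a typical box, fix the coordinates with $\gamma_i\neq\gamma_\circ$. At least $\log L/(4|\Gamma|)$ coordinates remain. Condition on their symbols at the fixed ramified primes, and at $p$ if $Q=\Q$. This determines the local conditions at those primes, and so it determines the group $H$ of Section \ref{sec:rank}. Fixing silent coordinates afterwards does not change $H$.

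As in the definition of strata, we may discard the symbol classes of measure less than $\exp(-(\log L)^4)$. Since $\chi'(\calJ)=\mu_m$, Lemma \ref{lem:cheb}(2) shows that the number $s_0$ of active coordinates among the remaining ones is still binomial with parameter $1/m$, up to a negligible error. Its variance is $\gg\log L$. So $|s_0-h|\geq(\log L)^{1/3}$ with probability $1-o(1)$.

If $h\geq s_0+(\log L)^{1/3}$, then $d\geq h-s_0\to\infty$. If $s_0\geq h+(\log L)^{1/3}$, we fix the silent coordinates and apply \eqref{eq:ranklaw}. Let $c(X)$ be the probability of the second case. Then $\PP_X(d=j)=c(X)\mu_j+o(1)$ for each $j$. The first assertion follows from Corollary \ref{cor:higher} and Proposition \ref{prop:compare}(1), and the second from \eqref{eq:sellaw}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Write $\Gamma=\langle\gamma\rangle\times\Gamma'$ with $|\gamma|=p$, and put $\nu=\sum_{j=1}^p\gamma^j$. Let $M$ be an isotypic component of $\Cl(K)[p^\infty]$ for $\Gamma'$. Two idempotents $e_0,e_1$ belong to this component, with $e_0M=M/(\gamma-1)M$ and $e_1M=M/\nu M$. We must show that $\nu M\to e_0M$ is injective.

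The operator $\nu$ factors through the class group of $K^{\langle\gamma\rangle}$. So $\nu M=0$ for the trivial component, and $|\nu M|\leq|e_0\Cl(F)|$ for the others. The image of $\nu M$ in $e_0M$ is $p\,e_0M=I_{e_0}\cdot e_0\Cl(K)$. By Theorem \ref{thm:B}(2), this has order $|e_0\Cl(F)|$ with probability tending to $1$. Hypothesis \eqref{eq:H} is verified for the stated cases in Section \ref{sec:proofA}.
\end{proof}

We end this section by showing that a bound of the shape \eqref{eq:H} cannot be avoided.

\begin{proposition}\label{prop:necessary}
Suppose that $e$ is mixed, that $\chi$ is not injective on $\Gamma_p$, and that \eqref{eq:prob} holds for all $M$. Then $\PP_X(d_0>3|\Gamma|\log\log X)\to0$.
\end{proposition}

\begin{proof}
In this case $\chi(\gamma_*)=1$ and $I_e=(|\gamma_*|)$. On a typical box, fix the coordinates with $\gamma_i\neq\gamma_*$, so that $\chi$ is constant. Fix $t$ and suppose $d\geq t$. Apply Lemmas \ref{lem:cheb}(1) and \ref{lem:cocycles} to $t$ independent classes in $H_K^*$. With probability $1-o(1)$, there is a set $\Sigma$ of $t$ special primes such that evaluation at Frobenius maps $H_K^*$ onto $k^\Sigma$.

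In the notation of the proof of Proposition \ref{prop:compare}, let $\calM'\subset\calM$ consist of the classes that lie in $\calL_v$ outside $\Sigma$. Consider
\[
\calM'\longrightarrow\bigoplus_{v\in\Sigma}\calM_v/\calL_v\simeq W[\varpi]^t .
\]
The inverse limit of the dual Selmer groups of the $\Sel(K)[\lambda^N]$ is torsion free, and it has rank one by the Greenberg--Wiles formula because $\Sel(K)$ is finite. So the cokernel of this map is cyclic by Poitou--Tate duality. On the other hand, reciprocity against $H_K^*$ shows that $(\varpi/\lambda)\calM'[\varpi]$ is unramified at $\Sigma$. Hence $\calM'[\varpi]$ maps into $\lambda W[\varpi]^t$. It follows that $\varpi\calM'\simeq\calM'/\calM'[\varpi]$ has rank at least $t-1$, and so does $I_e\cdot e\Cl(K)$.

Thus \eqref{eq:prob} forces $d$ to be bounded in probability. By \eqref{eq:omega}, $\omega\leq2|\Gamma|\log L$ with probability $1-o(1)$. We conclude by \eqref{eq:trivial}.
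\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sec:proofA}

\subsection{Bounds for the rank of $\Cl(F)$}

\begin{lemma}\label{lem:transfer}
Let $r\geq1$ and $b\geq0$. Suppose that
\[
\sum_{\rDisc F\leq Y}|k|^{2rd_0}\ll Y(\log2Y)^b,
\]
where $F$ ranges over the $\chi'(\Gamma)$-extensions of $Q$ split at $\infty$. Then $\EE_X|k|^{rd_0}\ll L^{B}$, where $B$ depends only on $\Gamma$ and $b$. If $r\geq(B+1)/\delta$, then $\PP_X(d_0>\delta\log L)\ll L^{-1}$.
\end{lemma}

\begin{proof}
Let $\omega_F$ be the number of primes ramified in $F$. By \eqref{eq:HR}, $F$ arises from $O(|\Gamma|^{\omega_F}L^{|\Gamma|}X/\rDisc F)$ fields $K$. Since $\#\calA(X)\gg X/L$, Cauchy--Schwarz gives
\[
\EE_X|k|^{rd_0}\ll L^{|\Gamma|+1}\Big(\sum_{\rDisc F\leq X}\frac{|k|^{2rd_0}}{\rDisc F}\Big)^{1/2}\Big(\sum_{\rDisc F\leq X}\frac{|\Gamma|^{2\omega_F}}{\rDisc F}\Big)^{1/2}\ll L^{|\Gamma|+1+(b+1+|\Gamma|^3)/2}.
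\]
The last assertion is Markov's inequality, as $|k|\geq3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}(1)]
Landesman and Levy \cite[Theorem 1.3.2]{LL} prove the Cohen--Lenstra--Martinet moments over $\F_q(t)$. We use the following case. If $q$ is large in terms of $m$ and the module $V^{j}$, then the average of $\#\Sur_\Gamma(\Cl(F),V^j)$ over the fields $F$ in Lemma \ref{lem:transfer} tends to $|V|^{-j}$. (Their statement also prescribes a lifting invariant. It lies in a $p$-group and is killed by $q-1$ \cite{Liu2}, so here it is trivial.)

There are $O(Y(\log2Y)^m)$ such fields, and $|k|^{jd_0}\ll1+\#\Sur_\Gamma(\Cl(F),V^j)$. So Lemma \ref{lem:transfer} gives a constant $B=B(\Gamma)$ such that
\begin{equation}\label{eq:LL}
\EE_X|k|^{rd_0}\ll L^B\qquad\text{whenever }q\geq q_0(\Gamma,r).
\end{equation}
One value $r\geq(B+1)/\delta$ gives \eqref{eq:H}, and Theorem \ref{thm:B} applies.
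\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}(3)]
Write $F=\Q(\sqrt D)$ with $D$ a positive fundamental discriminant, and put $h_3(D)=|\Cl(F)[3]|=3^{d_0}$. We use a weighted Davenport--Heilbronn bound of Chan, Koymans, Pagano and Sofos. If $f\geq0$ is multiplicative and bounded on prime powers, then
\[
\sum_{D\leq Y}h_3(D)f(D)\ll\frac Y{\log2Y}\exp\Big(\sum_{\ell\leq Y}\frac{f(\ell)}\ell\Big).
\]
This is \cite[Theorem 2.3]{CKPS}, applied to the discriminants weighted by $h_3(D)-1$ as in \cite[\S3]{CKPS}, together with \eqref{eq:HR}.

Write $g(\ell)=g_1(\ell)+g_2(\ell)$, where $g_1(\ell)$ counts the $\phi_\ell$ with $\chi'\circ\phi_\ell\neq1$. Then $\sum_{\ell\leq Y}g_i(\ell)/\ell=b_i\log\log Y+O(1)$ with $b_1,b_2>0$. Put $f(D)=\prod_{\ell\mid D}g_1(\ell)$. By \eqref{eq:HR} and dyadic summation,
\[
\sum_{K\in\calA(X)}3^{d_0}\ll\sum_{D\leq4X}h_3(D)f(D)\frac XD\Big(\log\frac{8X}D\Big)^{b_2-1}\ll XL^{b_1+b_2-1}.
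\]
By \eqref{eq:count}, $\EE_X3^{d_0}\ll1$. This gives \eqref{eq:H}, and Theorem \ref{thm:B} applies.
\end{proof}

\subsection{The function field moments}

\begin{proof}[Proof of Theorem \ref{thm:A}(2)]
By Proposition \ref{prop:compare}(2), $\#\Sur(I_e\cdot e\Cl(K),M)^2\leq|k|^{rd}$, where $|k|^r=|M|^2$. By part (1) and uniform integrability, it suffices to show that $\EE_X|k|^{rd}\ll1$ when $q$ is large in terms of $\Gamma$ and $r$.

We first claim that for every $\epsilon>0$,
\begin{equation}\label{eq:weak}
\EE_X|k|^{2rd}\ll L^\epsilon\qquad\text{if }q\geq q_0(\Gamma,r,\epsilon).
\end{equation}
Form boxes with a small $\theta$, and form the strata in which exactly the active coordinates are free. The fields outside these strata, and those with $d_0>(\log L)^2$, have probability $O_A(L^{-A})$ for every $A$, by Lemma \ref{lem:typical} and \eqref{eq:LL}. They contribute $o(1)$, by \eqref{eq:trivial}, \eqref{eq:omega}, \eqref{eq:LL} and H\"older's inequality. By Proposition \ref{prop:rank}(1) and \eqref{eq:h}, the remaining fields contribute
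\[
\ll\EE_X|k|^{4r(d_0+\omega')}\leq\big(\EE_X|k|^{8rd_0}\big)^{1/2}\big(\EE_X|k|^{8r\omega'}\big)^{1/2}.
\]
The second expectation is $O(L^\epsilon)$ for small $\theta$, by \eqref{eq:omega}. The first is $O(L^{8rB/r'})$ for any $r'\geq8r$ with $q\geq q_0(\Gamma,r')$, by \eqref{eq:LL} and Jensen's inequality. This proves \eqref{eq:weak}.

Now take the strata used in the proof of Theorem \ref{thm:B}(1). Let $\calG$ be the union of the events given by Proposition \ref{prop:rank}(2) with $t=0$. Then $\EE_X1_\calG|k|^{rd}\ll1$. By that proposition, Lemmas \ref{lem:typical} and \ref{lem:transfer}, and Corollary \ref{cor:many}, the complement of $\calG$ has probability $O(L^{-c})$ with $c=c(\Gamma)>0$. By Cauchy--Schwarz and \eqref{eq:weak} with $\epsilon=c/2$, the complement contributes $o(1)$.
\end{proof}

\end{document}
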